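# Shift equivalence determines whether a mixing subshift of finite type has a root

Claude

*Autonomous unpublished manuscript*

**Abstract**

We solve the root problem for mixing shifts of finite type. A $k$th root of the shift on the dimension group is induced by a $k$th root of the shift itself exactly when it satisfies the Perron and net trace conditions.

## 1. Introduction

The root problem asks which shifts of finite type (SFTs) are $k$th powers of homeomorphisms. Lind answered it for full shifts by means of entropy [14], and Boyle, Lind and Rudolph studied roots through the dimension group [4].

Let $A$ be a primitive matrix, with dimension group $G_A$ and shift automorphism $s_A$. A $k$th root of $\sigma_A$ is itself conjugate to a mixing SFT, and it induces an automorphism $\beta$ of $G_A$ with $\beta^k=s_A$. This $\beta$ is necessarily *admissible*, by which we mean:

1. it has a simple positive eigenvalue larger than the modulus of every other eigenvalue;
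2. $\sum_{d\mid n}\mu(n/d)\operatorname{tr}\beta^d\ge 0$ for all $n\geq1$, where $\mu$ is the Möbius function.

There is reason to expect further conditions. Kim, Roush and Wagoner found automorphisms of the ordered dimension module which no automorphism of the shift induces [13]. Kim and Roush found shift equivalent primitive matrices whose shifts are not conjugate [12]. So even shift equivalence to the $k$th power of an SFT does not evidently yield a root. We show that no further condition exists.

ROOT THEOREM 1.1. *Let $A$ be a primitive integral matrix with spectral radius greater than one, and let $\beta$ be an automorphism of $G_A$ with $\beta^k=s_A$. There is an automorphism $\phi$ of $\sigma_A$ which induces $\beta$ and satisfies $\phi^k=\sigma_A$ if and only if $\beta$ is admissible.*

Thus $\sigma_A$ has a $k$th root if and only if $A$ is shift equivalent over $\mathbb Z$ to $B^k$ for some integral matrix $B$ satisfying 1 and 2. The matrix $B$ may have negative entries.

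The closest realization results are those of Boyle and Handelman [2], who realize eventually positive classes, and of Kim, Ormes and Roush [11], who realize the nonzero spectrum. Neither prescribes a conjugacy class. Conjugacy of mixing SFTs has recently been proved decidable [6]. We use nothing from [6]. Our Sections 3–6 give a sufficient condition for conjugacy which may well overlap with that work, and what we claim as new is the Root Theorem.

The proof constructs a family of candidate roots. The obstruction to a conjugacy from $\sigma_A$ to the $k$th power of a candidate lies in $K_2(\mathbb Z[t]/t^L)$. Changing the candidate changes the obstruction by a transfer, and there are enough transfers to cancel it.

Several of the tools have earlier sources. Positive equivalence of polynomial matrices is from Boyle and Wagoner [5]. Removing loops to match two systems is an idea of Boyle, Buzzi and Gómez [1]. Following a path by small equivalences goes back to the path method of Kim and Roush (see [3]). Wagoner [19] brought $K_2$ of truncated polynomial rings into the subject.

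## 2. General background

For SFTs and dimension groups see [15]. A *presentation* is a square matrix $P$ over $\mathbb Z^+[t]$ with $P(0)$ nilpotent. Each term $t^d$ of $P_{ij}$, counted with multiplicity, is an edge of length $d$ from state $i$ to state $j$.

A point of $\sigma_P$ is a doubly infinite path with integer times attached to its vertices, an edge of length $d$ taking time $d$. The map moves the clock by one unit. This is an SFT, and $\sigma_{tA}=\sigma_A$. Its dimension module is
$$\operatorname{coker}(I-P)=\mathbb Z[t]^N/\mathbb Z[t]^N(I-P),$$
on which $t$ acts as the inverse of the shift.

An *equivalence* is an equation $UMV=M'$ with $U,V$ invertible. The matrix $V$ then induces an isomorphism of cokernels. We identify the cokernels of $M$ and $M\oplus I$. We write $E_{ij}$ for a matrix unit and $e_{ij}(a)=I+aE_{ij}$ for $i\ne j$.

The following operations give conjugacies [5].

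* Replace an edge $e$ from $i$ to $j\neq i$ by the edges $ee'$, where $e'$ runs over the edges leaving $j$. This is an elementary row operation on $I-P$. There is a column version.
* Out-split a state: divide its row between two states, and give both a copy of its column. There is an in-splitting version.
* Erase a state without loops, replacing the two-edge paths through it by edges.

After an identity block is added, each is an equivalence by elementary matrices. For an out-splitting, subtract one of the two columns from the other, add the two rows, and clear the remaining row. In each case the conjugacy induces the corresponding isomorphism of cokernels, up to a power of $t$. All our conjugacies are composites of these, so we may follow their action on dimension modules by following the equivalences.

REPLACEMENT LEMMA 2.1. *Suppose $P,P'$ are presentations, and $I-P'$ arises from $I-P$ by adding to one row a $\mathbb Z[t]$-combination of the other rows. Then this equivalence is induced by a conjugacy. The same holds for columns.*

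*Proof.* The altered row is $P'_i=P_i-q+qP$, where $q$ is a row vector with $q_i=0$. Suppose $q$ has a positive coefficient, and let $d$ be the least degree in which this happens. Among the states $j$ for which $q_j$ is positive in degree $d$, choose one receiving no edge of length zero from another. The coefficient of $t^d$ in $(qP)_j$ is then nonpositive, so $P_{ij}$ contains $t^d$. The first operation above, applied to this edge, reduces $q_j$ by $t^d$. Continue until $q\le0$, and then argue from $P'$ with $-q$. □

Finally put $t=s^k$. For a matrix $M$ over $\mathbb Z[s]$, let $T(M)$ be the same linear map written over $\mathbb Z[t]$ in the basis $1,s,\dots,s^{k-1}$. If $P$ is a presentation over $\mathbb Z^+[s]$, then $T(P)$ presents $(\sigma_P)^k$, because its states record the time modulo $k$.

## 3. Power series models

Fix $f\in\mathbb Z[t]$ with $f(0)=1$ having a unique zero of least modulus. Assume this zero is simple and equals $1/\lambda$, with $\lambda>1$. Then
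$$f=\prod_{d\ge1}(1-t^d)^{o_d},\qquad o_d\sim\lambda^d/d .$$
A *radius* is a number $\rho\in(1/\lambda,1)$ such that $f$ has no other zero in $|t|\le\rho$. We allow ourselves to decrease the radius finitely many times.

Let $\mathcal A$ be the Banach algebra of real series with $\|a\|=\sum|a_d|\rho^d<\infty$. Let $\mathcal O$ be its subring of series with integer coefficients (compare [8]). Matrices carry the maximum row sum norm, and inequalities between series are coefficientwise. A series is *full* if all but finitely many of its coefficients are positive.

We use two facts about these rings.

* If $a\in\mathcal A$ and $a(1/\lambda)=0$, then $a/f\in\mathcal A$. The quotient depends continuously on $a$, and it lies in $\mathcal O$ if $a$ does.
* Evaluation at $1/\lambda$ maps $\mathcal O$ onto $\mathbb R$, by expansion in base $\lambda$.

Let $\mathcal R$ be the ring of norm convergent sequences in $\mathbb Z[t]$. Taking limits maps $\mathcal R$ onto $\mathcal O$.

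*Definition* 3.1. A *model* is a nonnegative square matrix $Q$ over $\mathcal O$ with strongly connected graph, $Q(0)$ nilpotent and $\det(I-Q)=f$. A *move* from one model to another is a splitting, or a multiplication of $I-Q$ on either side by $e_{ij}(q)$ with $q\ge0$.

For a model, $Q(1/\lambda)$ has spectral radius one. Its proper principal submatrices have spectral radius less than one.

LEMMA 3.2. *Suppose a move takes $Q$ to $Q'$, and presentations $P_m$ converge to $Q$. Then for large $m$ there are presentations $P_m'$ conjugate to $P_m$ and converging to $Q'$. The equivalences are given by words in elementary matrices over $\mathcal R$, whose limits depend only on the move.*

*Proof.* Choose $\nu_m\to\infty$ with $P_m\equiv Q \bmod t^{\nu_m}$. For a row or column move, use $q$ truncated below degree $\nu_m$. The result agrees with $Q'$ below that degree, and nothing is subtracted in higher degrees. It is therefore a presentation, and Lemma 2.1 applies. For a splitting, give one state the truncation of its share and the other state the rest. □

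Call a model *looped* if it has at least two states, the states with loops span a strongly connected graph, and every state has an edge to and an edge from that graph. A presentation of a mixing SFT of positive entropy can be made looped: erase states without loops, and split if only one state remains.

A *scaffold* for a model $Q$ with $Q(0)=0$ is a presentation $S\le Q$ such that

* $S$ is strongly connected, and its cycle lengths have greatest common divisor one;
* $S(\rho)$ has spectral radius greater than one;
* no row of $Q-S$ is zero.

COMMON LIMIT LEMMA 3.3. *Let two looped models and an integer $N_0$ be given. For $\rho$ close enough to $1/\lambda$, moves take both, up to renumbering, to a single model which has a scaffold and at least $N_0$ states.*

*Proof.* We first make every entry of each model nonzero. If $j$ has a loop, the row move along an edge from $i\neq j$ to $j$ makes every follower of $j$ a follower of $i$, and makes no entry zero. In a looped model, repeating this fills the matrix.

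Call state $0$ the hub. Perform Gaussian elimination on the rows and columns of the other states. The multipliers $Q_{ij}/(1-Q_{jj})$ and $Q_{ji}/(1-Q_{jj})$ are nonnegative. We reach a *star*, whose nonzero entries are
$$Q_{00}=h,\qquad Q_{0i}=b_i,\qquad Q_{i0}=c_i,\qquad Q_{ii}=u_i .$$
Call the $u_i$ *pivots*, and put $g=h+\sum b_ic_i/(1-u_i)$. Then
$$f=(1-g)\prod_i(1-u_i).\tag{3.1}$$
We use three operations on stars.

*Thinning.* If $t^a$ occurs in $b_i/(1-u_i)$, the row move with multiplier $(b_i-t^a)/(1-u_i)\ge0$ replaces $b_i$ by $t^a$. Column moves do the same for $c_i$. The pivots and $g$ do not change. Since $u_i\ne0$, the exponents can be arbitrarily large, so $h$ can be made to agree with $g$ to any order.

*Peeling a pivot.* Suppose $u_i=u+u'$, with both summands nonzero and nonnegative. A column move replaces $c_i$ by $c_iu_i$, which has at least two terms. Out-split $i$, giving the loops $u$ to one copy, the loops $u'$ to the other, and some exits to each. Elimination yields a star in which $u_i$ is replaced by the pivots $u$ and $u'/(1-u)$.

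*Peeling the hub.* Suppose $0\le u\le h$ and $u\ne0,h$. Out-split the hub, giving the new state only the loops $u$. Remove the edges from the old nonhub states to the new state by row moves. We get a star with a new pivot $u$, in which $h$ becomes $h-u$ and $g$ becomes $(g-u)/(1-u)$. Each old $c_i$ is divided by $1-u$. If we in-split instead, each old $b_i$ is divided by $1-u$.

We now match the pivots of the two stars. Choose $C$ and $\theta\in(1,\lambda)$ so that the coefficients of $1/(1-u_i)$ are at most $C\theta^d$ for all the initial pivots on both sides.

Given $n$, repeatedly peel a lowest term of degree at most $n$ from the hub and from each pivot which is not a single term, thinning when necessary. This process ends. The pivots are then terms $t^d$ with $d\le n$, together with *remainders* of order greater than $n$. Each initial pivot leaves at most one remainder $u$, and $1/(1-u)$ still obeys the bound $C\theta^d$.

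By (3.1), the pivot $t^d$ occurs $o_d$ times on each side for $d\le n$. For $n<d\le2n$, the coefficient of $t^d$ in $g$ is $o_d-O(\theta^d)$. So for large $n$ we can peel
$$w=\lfloor o_{n+1}/2\rfloor t^{n+1}+t^{n+2}$$
from both hubs, and the number $\theta_1$ defined by $w(1/\theta_1)=1$ exceeds $\theta$. On both sides the coefficients of $g$ are now eventually at least $c\theta_1^d$, for some $c>0$.

Take a much larger $n'$, and peel the terms of degree at most $n'$ from the hubs and remainders, leaving $w$ alone. No coefficient of $g$ beyond degree $n'$ decreases. By (3.1), the two lists of pivots agree except for the remainders. The lists have at least $N_0$ members if $n'$ is large.

Now peel each side's remainders from the other side's hub. To see that this is possible, note that the number of remainders is bounded independently of $n'$. Their coefficients vanish through degree $n'$ and are at most $C\theta^d$ beyond it. For large $n'$, the coefficients of $g$ beyond degree $n'$ therefore stay above $c\theta_1^d/2$ throughout. Every $1/(1-u_i)$ has coefficients $O(\theta_1^d)$, so before each peeling we can thin until the coefficients of $g-h$ are below $c\theta_1^d/8$. The remainder to be peeled is then at most $h$.

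The stars now have the same pivots, and hence the same $g$. Choose $w'=t^d+t^{d+1}$ and thin so that $3w'\le h$ on both sides. Peel $w'$ by out-splitting, and again by in-splitting. Since $1/(1-w')$ is full, all the series $b_i/(1-u_i)$ and $c_i/(1-u_i)$ are now full. For any large $a$ we may thin every $b_i$ and $c_i$ to $t^a$. The two stars are then equal.

Before choosing $a$, fix $\rho$ so that all series used so far, including the $1/(1-u_i)$, lie in $\mathcal O$. The series $g$ is full and $g(1/\lambda)=1$. Choose a polynomial $0\le h_0\le g$ with two consecutive exponents and $h_0(\rho)>1$. For large $a$, the hub loops $h_0$ and the edges $t^a$ form a scaffold. □

## 4. Repairing negative coefficients

Fix a model $Q$ with scaffold $S$. We attach an SFT to every polynomial matrix near $I-Q$, whatever the signs of its coefficients.

A *repair* of a polynomial matrix $M$ is a triple $(S',q,D)$ of matrices over $t\mathbb Z^+[t]$ such that
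$$M=(I-q)(I-S')-D .$$
It gives the presentation
$$\begin{pmatrix}S'&I\\ D&q\end{pmatrix}.\tag{4.1}$$
Put $\Delta=I-S'-M$. In $I$ minus (4.1), subtracting $q$ times the upper rows from the lower rows gives
$$\begin{pmatrix}I-S'&-I\\ -\Delta&I\end{pmatrix}.\tag{4.2}$$
Two more block operations give $M\oplus I$. So the upper generators identify the dimension module of (4.1) with $\operatorname{coker}M$. By Lemma 2.1, repairs of $M$ with the same $S'$ give conjugate SFTs, compatibly with this identification. When $M$ has a repair with $S'=S$, we denote the SFT by $X(M)$.

REPAIR LEMMA 4.1. *There is $\delta>0$ such that $X(M)$ is defined for every polynomial $M$ within $\delta$ of $I-Q$. For such matrices the following hold.*

(a) *If $M=I-P$ for a presentation $P$, then $X(M)$ is conjugate to $\sigma_P$.*

(b) *An elementary row or column operation from $M$ to $M'$, with multiplier of norm less than $\delta$, is induced by a conjugacy $X(M)\to X(M')$.*

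(c) *There is a model $Q^\sharp=\left(\begin{smallmatrix}S&I\\ D&q\end{smallmatrix}\right)$, for a smaller radius, with every entry of $D$ and $q$ full. Every polynomial sequence $M_m\to I-Q$ has repairs whose presentations converge to $Q^\sharp$.*

*Proof.* By Perron–Frobenius theory there is $\theta$ such that the coefficients of every entry of $(I-S)^{-1}$ eventually lie between positive multiples of $\theta^d$. The scaffold conditions give $1/\rho<\theta<\lambda$.

Choose $F\le Q-S$ with exactly one edge in each row. Let $R$ be the matrix all of whose entries equal $\sum_{d\ge d_0}\lceil\rho^{-d}\rceil t^d$. Since $R(1/\theta)\to0$ as $d_0\to\infty$, for large $d_0$ we have
$$q:=(F-R)(I-S)^{-1}\ \ge\ \tfrac12F(I-S)^{-1}.$$
We also take $d_0$ larger than the degrees of $S$ and $F$.

Suppose $M=I-S-\Delta$ is within $\rho^{d_0}$ of $I-Q$. The coefficients of their difference vanish through degree $d_0$, and are bounded by $\rho^{-d}$ beyond it. Hence
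$$\Delta-q(I-S)=\Delta-F+R\ge0 .$$
If $q_L$ is $q$ truncated below a degree $L>\deg\Delta$, then also $\Delta-q_L(I-S)\geq0$. This gives a repair. Letting $L\to\infty$ along a sequence proves (c), with $D=Q-S-F+R$ and any radius less than $1/\theta$.

For (a), use the repair $(S,0,P-S)$ and erase the lower states.

For (b), take $\delta$ so small that all the matrices to be repaired below are within $\rho^{d_0}$ of $I-Q$. If $M'=e_{ij}(a)M$, repair both with the same $q_L$. The two matrices differ in lower row $i$ by a combination of the other rows, as (4.2) shows. Lemma 2.1 applies.

For columns, we first show that a repair with $S'=S+Z$ also gives $X(M)$, if $Z\ge0$ is a small polynomial matrix. Let $(S,p,D')$ repair $M+Z$. Then
$$(S,\ p,\ D'+Z)\qquad\text{and}\qquad(S+Z,\ p,\ D'+pZ)$$
both repair $M$. They differ by adding the second block of columns, multiplied by $Z$, to the first. Lemma 2.1 proves the claim.

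Now let $M'=Me_{ij}(a)$. Treating the positive and negative parts of $a$ separately, we may assume $a\ge0$. Put $Z=aE_{ij}$ and take a repair $(S+Z,p,D'')$ of $M$. Since $Z^2=0$, multiplying the first block of columns by $I+Z$ gives the repair
$$(S+SZ,\ p,\ D''(I+Z))$$
of $M'$. Apply Lemma 2.1 and the claim. □

## 5. Short words in the Steinberg group

Let $\Lambda$ be a commutative ring and $N\ge5$. The Steinberg group $\mathrm{St}_N(\Lambda)$ has generators $x_{ij}(a)$. It maps onto the elementary group $E_N(\Lambda)$, with kernel $K_2(N,\Lambda)$. Its elements act on matrices through this map. The kernel of $\mathrm{St}_N(\Lambda)\to\mathrm{St}_N(\Lambda/J)$ is the normal closure of the $x_{ij}(a)$ with $a\in J$. We need the following results.

* **(K1)** $K_2(N,\Lambda)$ is central in $\mathrm{St}_N(\Lambda)$ [10].
* **(K2)** The normal closure in $E_N(\Lambda)$ of the $e_{ij}(a)$, $a\in J^2$, lies in the subgroup generated by the $e_{ij}(a)$, $a\in J$ [18].
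* **(K3)** $\mathrm{SL}_N(\mathbb Z[t])=E_N(\mathbb Z[t])$ [17].
* **(K4)** $K_2(N,\mathbb Z[t]/t^L)$ equals the stable group $K_2(\mathbb Z[t]/t^L)$ [9].

Given $n$, put
$$G=\{U\in\mathrm{SL}_N(\mathcal A):U\equiv I \bmod t^{2n}\},\qquad\Gamma=G\cap\mathrm{SL}_N(\mathcal O).$$
The homotopy $U(t)\mapsto U(\tau t)$ contracts $G$.

PATH LEMMA 5.1. *We have $\mathrm{SL}_N(\mathcal O)=E_N(\mathcal O)$. Moreover, for $\varepsilon>0$ and all large $n$, the following holds. Suppose $u\in\mathrm{St}_N(\mathcal O)$ is trivial modulo $t^{4n}$, and $U_\tau$ is a path in $G$ from $I$ to the matrix of $u$. For every fine enough subdivision $0=\tau_0<\dots<\tau_l=1$, we can write $u=w_l\cdots w_1$ so that*

* *each $w_j$ is a word in generators $x_{pq}(a)$ with $\|a\|<\varepsilon$;*
* *while the letters of $w_j$ are being applied, the partial product has the form $WU_{\tau_j}$ with $\|W-I\|<\varepsilon$.*

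*Proof.* The implied constants depend only on $N$ and $\rho$.

For $U\in G$, choose $W=I+\sum_{d\ge2n}W_dt^d$ degree by degree, with the entries of $W_d$ in $[0,1)$, so that $WU$ is integral. Then $\det W=\det(WU)$ lies in $\mathcal O$ and is $1+O(\rho^{2n})$. Divide the first row of $W$ by it. Now $WU\in\Gamma$ and $\|W-I\|=O(\rho^{2n})$. We call such an element a *rounding* of $U$.

An element of $\Gamma$ within $O(\rho^{2n})$ of $I$ is the matrix of a *short word*, meaning a word of length $O(1)$ whose entries have norm $O(\rho^n)$. Indeed, Gaussian elimination reduces this to diagonal blocks $\operatorname{diag}(1+ab,(1+ab)^{-1})$, with $a=t^n$ and $\|b\|=O(\rho^n)$. These are obtained by elimination from $e_{12}(a)e_{21}(b)$.

Given $\gamma\in\Gamma$, take a path in $G$ from $I$ to $\gamma$. Subdivide it finely, and round the interior division points to elements $\gamma_j$. Write each $\gamma_j\gamma_{j-1}^{-1}$ as a short word. This shows $\Gamma\subset E_N(\mathcal O)$. Since $\mathrm{SL}_N(\mathbb Z[t]/t^{2n})$ is elementary, the first assertion follows.

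Call a product of at most four short words a *short relation* if its matrix is $I$. By (K1), the short relations generate a central subgroup $K$. Let $\psi(\gamma)\in\mathrm{St}_N(\mathcal O)/K$ be the class of the word just constructed.

This class does not depend on the choices. Any two paths are homotopic, and after a fine grid on the homotopy is rounded, each cell contributes a short relation. Concatenating a path with a right translate of another shows that $\psi$ is a homomorphism. Rounding the path $e_{pq}(\tau a)$ within the matrices $e_{pq}(\cdot)$ shows that
$$\psi(e_{pq}(a))=x_{pq}(a)\qquad(a\in t^{2n}\mathcal O).$$

For $z\in\mathrm{St}_N(\mathcal O)$, the homomorphisms $\gamma\mapsto\psi(z\gamma z^{-1})$ and $\gamma\mapsto z\psi(\gamma)z^{-1}$ differ by central elements. They therefore agree on commutators. If $a\in t^{4n}\mathcal O$, then $e_{pq}(a)$ is a commutator in $\Gamma$. Hence $\psi$ sends the matrix of $zx_{pq}(a)z^{-1}$ to that element.

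The element $u$ is a product of such conjugates. So the word obtained from the path $U_\tau$ equals $u$ modulo $K$. Appending short relations to $w_l$ makes it equal to $u$. □

## 6. The obstruction

Let $Q$ be a model with a scaffold and $N\ge5$ states. Let the column $x$ span the kernel of $I-Q(1/\lambda)$. If $U(I-Q)V=I-Q$, then $V(1/\lambda)x$ is a nonzero multiple of $x$. We call $(U,V)$ *positive* if this multiple is positive. A bar denotes the limit of an object over $\mathcal R$.

CONJUGACY LEMMA 6.1. *There is an integer $L$ with the following property. Suppose $M$ and $M'$ are matrices over $\mathcal R$ with limit $I-Q$, and $uMv=M'$ with $u,v\in\mathrm{St}_N(\mathcal R)$. Suppose $(\bar u,\bar v)$ is positive, and both elements are trivial in $\mathrm{St}_N(\mathbb Z[t]/t^L)$. Then for large $m$ the equivalence $(u_m,v_m)$ is induced by a conjugacy $X(M_m)\to X(M'_m)$.*

*Proof.* Take $\varepsilon$ much smaller than $\delta/\|I-Q\|$, with $\delta$ from Lemma 4.1. Take $n$ from Lemma 5.1 and from its transposed version, and put $L=4n$.

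The map sending $V\in G$ to the direction of $V(1/\lambda)x$ is a fiber bundle over $S^{N-1}$. Local sections are given by products of matrices $e_{ij}(c\lambda^{2n}t^{2n})$. Since $G$ is path connected and the sphere is simply connected, the fiber containing $I$ is path connected. Choose a path $V_\tau$ in this fiber from $I$ to the matrix of $\bar v$, and put
$$U_\tau=(I-Q)V_\tau^{-1}\operatorname{adj}(I-Q)/f .$$
At $1/\lambda$ the columns of the adjugate are multiples of $x$, so the numerator vanishes there. Thus $U_\tau$ is a path in $G$ from $I$ to the matrix of $\bar u$, and $U_\tau(I-Q)V_\tau=I-Q$.

Apply Lemma 5.1 to $U_\tau$ and its transposed version to $V_\tau$, with a common subdivision, and interleave the words. This expresses $(\bar u,\bar v)$ as a finite chain of row and column operations with multipliers of norm less than $\varepsilon$. Each intermediate matrix is $W(I-Q)W'$, with $W,W'$ within $\varepsilon$ of $I$.

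Lift the letters to $\mathcal R$, obtaining $u',v'$. By Lemma 4.1(b), for large $m$ the equivalence $(u'_m,v'_m)$ is induced by a conjugacy from $X(M_m)$ to $X((u'Mv')_m)$.

Let $J\subset\mathcal R$ be the ideal of null sequences. Then $J=J^2$: a null sequence can be written $a_m=t^{l_m}b_m$, with $l_m\to\infty$ so slowly that $b_m\to0$. The elements $uu'^{-1}$ and $v'^{-1}v$ are trivial in $\mathrm{St}_N(\mathcal R/J)$. By (K2), their matrices are finite products of elementary matrices with multipliers in $J$. Lemma 4.1(b) applies to these for large $m$. □

We next show that transfers can cancel the classes in $K_2$ which may prevent us from applying this lemma. Let $t=s^k$, and let $\widetilde{\mathcal O}$ be the ring of integral series in $s$ for a radius $\tilde\rho<1$ with $\tilde\rho^k\ge\rho$. Let $\tilde N\ge5$ and $N\ge k\tilde N$. Writing a generator $x_{ij}(a)$ as a product over the entries of the block $T(a)$ defines a homomorphism
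$$T:\mathrm{St}_{\tilde N}(\widetilde{\mathcal O})\to\mathrm{St}_N(\mathcal O).$$
On stable $K_2$ it induces the transfer.

TRANSFER LEMMA 6.2. *Every element of $K_2(N,\mathbb Z[t]/t^L)$ is the image of a product $T(c)c_0$, with $c\in K_2(\tilde N,\widetilde{\mathcal O})$ and $c_0\in K_2(N,\mathbb Z)$.*

*Proof.* By (K4) we may work stably. Put $\Lambda=\mathbb Z[t]/t^L$ and $y=(-1)^{k-1}t$, which is the norm of $s$. By [16], $K_2(\Lambda)$ is generated by $K_2(\mathbb Z)$ and the Dennis–Stein symbols $\langle a,b\rangle$ with $a\in(y)$. In the conventions of [20, III.5], these satisfy
$$\langle a,b\rangle=\langle b,a\rangle^{-1},\quad\langle a,b\rangle\langle a,c\rangle=\langle a,b+c-abc\rangle,\quad\langle a,bc\rangle=\langle ab,c\rangle\langle ac,b\rangle .$$

For $a\in(y)$, the operation $b+c-abc$ makes $\Lambda$ a group. It agrees with addition on each $(y^j)/(y^{j+1})$, so this group is generated by the powers of $y$. Also $\langle a,1\rangle=1$ and $\langle a,y^j\rangle=\langle ay^{j-1},y\rangle^j$. Hence the symbols are generated by those of the form $\langle b,y\rangle$. Repeating the argument in the first variable, they are generated by the $\langle y^{j-1},y\rangle$, $j\ge1$.

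Since $1-y^j$ is a unit of $\widetilde{\mathcal O}$, the symbol $\langle y^j/s,s\rangle$ is defined in $K_2(\tilde N,\widetilde{\mathcal O})$. Over $\mathbb Z((s))$ it is the Steinberg symbol $\{1-y^j,s\}$. By the projection formula, its transfer is
$$\{1-y^j,y\}=\langle y^{j-1},y\rangle\in K_2(\mathbb Z((t))).$$
The same equality holds in $K_2(\mathbb Z[[t]])$, because this group injects into $K_2(\mathbb Z((t)))$. Indeed, in the localization sequence [20, V.6] the kernel is the image of the direct image map from $K_2(\mathbb Z)$. That map is zero by additivity, applied to the resolution $0\to\mathbb Z[[t]]\xrightarrow{t}\mathbb Z[[t]]\to\mathbb Z\to0$. Now reduce modulo $t^L$. □

## 7. The root

We prove Theorem 1.1. For necessity, a root $\phi$ is conjugate to a mixing SFT with dimension module $(G_A,\beta)$. Condition 1 is the Perron–Frobenius theorem, and the sums in condition 2 count its points of least period $n$.

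Now suppose $\beta$ is admissible. Choose an $s_A$-invariant lattice whose translates exhaust $G_A$. The sum of its images under $1,\beta,\dots,\beta^{k-1}$ is a $\beta$-invariant lattice. Let $B$ be the matrix of $\beta$ on it. Then $G_A=\operatorname{coker}(I-sB)$, with $s$ acting as $\beta^{-1}$. Put
$$\tilde f(s)=\det(I-sB),\qquad f(t)=\det(I-tA).$$
Let $\lambda$ be the Perron eigenvalue of $A$, and put $\eta=\lambda^{1/k}$.

*The candidates.* The theorem of Kim, Ormes and Roush [11] states that the nonzero spectrum of an integral matrix satisfying conditions 1 and 2 is the nonzero spectrum of a primitive integral matrix. So $\tilde f$ has a looped model. By Lemma 3.3 it has a model $\tilde Q$ with a scaffold, of a size $\tilde N$ at least $5$ and at least the size of $B$. Put $M_B=(I-sB)\oplus I$, of size $\tilde N$.

The matrices $M_B$ and $I-\tilde Q$ have the same determinant, and both have one-dimensional kernels at $1/\eta$. Evaluation at $1/\eta$ is onto $\mathbb R$. So there is $V\in E_{\tilde N}(\widetilde{\mathcal O})$ such that $M_BV$ and $I-\tilde Q$ have the same kernel there. Then
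$$(I-\tilde Q)\operatorname{adj}(M_BV)/\tilde f\in\mathrm{SL}_{\tilde N}(\widetilde{\mathcal O}).$$
By Lemma 5.1 there are $\tilde u,\tilde v\in\mathrm{St}_{\tilde N}(\widetilde{\mathcal O})$ with $\tilde uM_B\tilde v=I-\tilde Q$.

Let $c,c'\in K_2(\tilde N,\widetilde{\mathcal O})$ be parameters, to be chosen last. Write $c\tilde u$ and $\tilde vc'$ as words, truncate their letters, and apply them to $M_B$. This gives polynomial matrices equivalent to $M_B$ and converging to $I-\tilde Q$. Lemma 4.1(c) repairs them to presentations
$$Y_m\to\tilde Q^\sharp .$$
Each $Y_m$ has dimension module $\operatorname{coker}M_B$. The limit $\tilde Q^\sharp$ does not depend on $c,c'$. Neither do the limits of the block operations in (4.1) and (4.2).

*Comparison with $\sigma_A$.* The matrix $T(\tilde Q^\sharp)$ is a model for $f$. It is looped: by fullness each lower state has an edge to every state, and each upper state has an edge to a lower state. Let $P$ be a looped presentation of $\sigma_A$.

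Apply Lemma 3.3 to $P$ and $T(\tilde Q^\sharp)$. We obtain a model $Q$ with a scaffold, of a large size $N$. Let $L$ be given by Lemma 6.1. These choices do not depend on $c,c'$.

By Lemma 3.2 there are presentations $P_m\to Q$ of $\sigma_A$, and presentations $P'_m\to Q$ of $(\sigma_{Y_m})^k$. Put $M_0=(I-P)\oplus I$, of size $N$. We number its coordinates at the outset so that no renumbering is needed in Lemma 3.3.

By Fitting's theorem [7], an isomorphism between the cokernels of two injective square matrices is induced by an equivalence after identity blocks are added. So for $N$ large, our identification of both $\operatorname{coker}M_0$ and $\operatorname{coker}T(M_B)$ with $G_A$ is induced by an equivalence over $\mathbb Z[t]$ of size $N$. Changing a sign in an identity coordinate, we make its determinants one. It is then elementary by (K3).

Composing these equivalences gives $a,b,a',b'\in\mathrm{St}_N(\mathcal R)$ with
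$$aM_0b=(I-P_m)_m,\qquad a'M_0b'=(I-P'_m)_m .$$
Put $u=a'a^{-1}$ and $v=b^{-1}b'$. By (K1), the only effect of $c,c'$ on the limits $\bar u,\bar v$ is to multiply them by $T(c),T(c')$.

*Removing the obstruction.* Whenever $\alpha,\alpha'\in\mathrm{St}_N(\mathbb Z[t])$ satisfy $\alpha M_0\alpha'=M_0$, we may replace $(a,b)$ by $(a\alpha,\alpha'b)$. This does not change $P_m$. We make three adjustments.

First, suppose $(\bar u,\bar v)$ is not positive. Take for both $\alpha$ and $\alpha'$ a lift of a diagonal sign matrix of determinant one which is $-I$ on the block $I-P$. The pair becomes positive.

Second, $f$ is a unit modulo $t^L$. So there is a word $\alpha$, all of whose entries are polynomial multiples of $f$, with the same matrix as $\bar a^{-1}\bar a'$ modulo $t^L$. Write the matrix of $\alpha^{-1}$ as $I+fZ$. Then
$$M_0^{-1}\alpha^{-1}M_0=I+\operatorname{adj}(M_0)ZM_0$$
lies in $\mathrm{SL}_N(\mathbb Z[t])$. By (K3) it has a lift $\alpha'$. This matrix fixes the kernel of $M_0(1/\lambda)$ pointwise and induces the identity on $\operatorname{coker}M_0$.

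After this adjustment the pair is still positive, and the matrix of $\bar u$ is $I$ modulo $t^L$. So is the matrix of $\bar v$, because $I-Q$ is invertible modulo $t^L$. Thus both elements reduce into $K_2(N,\mathbb Z[t]/t^L)$.

Third, use Lemma 6.2 to choose $c,c'$, and to multiply $a,b$ by elements of $K_2(N,\mathbb Z)$, so that both reductions are trivial.

Lemmas 6.1 and 4.1(a) now give, for large $m$, a conjugacy from $\sigma_A$ to $(\sigma_{Y_m})^k$. Let $\phi$ be $\sigma_{Y_m}$ transported by this conjugacy. Then $\phi^k=\sigma_A$.

Our adjustments act on $\operatorname{coker}M_0$ by $\pm1$. So, up to sign and a power of $t$, the conjugacy induces the given identification of $G_A$ with $\operatorname{coker}M_B$. On that module $\sigma_{Y_m}$ acts as $s^{-1}$. Therefore $\phi$ induces $\beta$. □

## 8. Remarks

1. Let $Y$ be a mixing SFT. Every mixing SFT shift equivalent to $Y^k$ is conjugate to the $k$th power of a mixing SFT shift equivalent to $Y$. So the shift equivalence class of $Y$ contains at least as many conjugacy classes as that of $Y^k$.

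2. Suppose the characteristic polynomial of $A$ is irreducible, and regard $G_A$ as a subgroup of $\mathbb Q(\lambda)$. Then $\sigma_A$ has a $k$th root exactly when the positive number $\eta=\lambda^{1/k}$ lies in $\mathbb Q(\lambda)$, multiplication by $\eta$ preserves $G_A$, and the field traces of its powers satisfy condition 2. Condition 1 is automatic.

3. If the nonzero eigenvalues of $A$ are simple, the criterion is a finite computation. The rational centralizer of $s_A$ is a product of number fields, so its $k$th roots of $s_A$ can be listed and tested for preserving $G_A$. Given condition 1, condition 2 holds beyond a computable bound. For repeated eigenvalues the theorem is still an exact criterion, but we have not supplied an algorithm for testing it.

4. The irreducible case reduces to the mixing case. An infinite irreducible SFT of period $p$ has a $k$th root if and only if $k$ is prime to $p$ and the restriction of its $p$th power to a cyclic class has a $k$th root. For sufficiency, take the tower of height $p$ over that root. We have not treated reducible SFTs.

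5. The theorem is consistent with the counterexample of [12]. The $K_2$ classes are cancelled by the choice of root, and different parameters $c,c'$ may give nonconjugate SFTs $\sigma_{Y_m}$.
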